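\documentclass{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bd}{{\sc Proof}.\ \ }
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fs}{{\mathfrak s}}
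\newcommand{\fj}{{\mathfrak j}}
\newcommand{\bs}{\backslash}

\begin{document}

\title{Horocycle flows determine the surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Borel map intertwining the horocycle flows of two
nonelementary hyperbolic surfaces exists only if the first surface covers
the second, and that nonelementary surfaces with topologically equivalent
horocycle flows are isometric. No finiteness is assumed. We prove analogous
results for all Zariski dense discrete subgroups of semisimple Lie groups.
\end{abstract}

\maketitle

\section{Introduction}

A map between the phase spaces of two flows is called a {\em
semiconjugacy} if it commutes with the flows. A homeomorphism is called a
{\em topological equivalence} if it carries orbits onto orbits. For the
horocycle flows of closed hyperbolic surfaces, such maps are scarce.
M. Ratner \cite{R1}, \cite{R2} proved that measure preserving
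semiconjugacies are algebraic, and B. Marcus \cite{Mar} proved that a
topological equivalence forces the surfaces to be isometric. These
theorems were carried over to lattices in other Lie groups in \cite{W1},
\cite{Be}, \cite{W2}.

In infinite volume, versions of Ratner's theorem are known for
geometrically finite groups of rank one \cite{FS}, \cite{MO1}, \cite{Wa}
and for some abelian covers \cite{P}. See also \cite{F} for the dual
actions on spaces of horospheres. These results concern maps which respect
particular measures, and they depend on the recurrence of those measures.
For a general surface, much of Ratner's theory is known to break down.
M. Kulikov \cite{K} found a horocycle flow with no minimal set at all, and
S. Matsumoto \cite{M} showed that this happens on every tight surface, that
is, on every open surface exhausted by compact subsurfaces whose boundary
components are geodesics of bounded length. Orbit closures can be fractal
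\cite{FLM}, and there can be exotic minimal sets and exotic invariant
measures \cite{DFLM}. We show that, in spite of this, the rigidity of maps
holds for every nonelementary surface, once measure is replaced by Baire
category.

\begin{theorem}\label{surf}
Let $\Sigma$ and $\Sigma'$ be nonelementary complete oriented hyperbolic
surfaces, and denote their horocycle flows by $\{h^s\}$.

(1) Let $\psi:T^1\Sigma\to T^1\Sigma'$ be a Borel semiconjugacy. Then there
are an orientation preserving Riemannian covering $p:\Sigma\to\Sigma'$ and
$s\in\R$ such that $\psi=h^s\circ Dp$ on a residual subset of the
nonwandering set.

(2) If moreover $\Sigma$ is of the first kind and $\psi$ is injective, then
$p$ is an isometry.

(3) If the two horocycle flows are topologically equivalent, then $\Sigma$
and $\Sigma'$ are isometric.
\end{theorem}

Our method works in any rank and for any unipotent action as the target.
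Let $G$ be a connected semisimple Lie group with trivial center and no
compact factors, $P=MAN$ a minimal parabolic subgroup, and $\Gamma$ an {\em
arbitrary} Zariski dense discrete subgroup. Put $X=\Gamma\bs G$. The role of
the nonwandering set is played by a minimal set $E\subset X$ of the identity
component $P^\circ$. Let $L$ be a closed subgroup of $GL(d,\R)$, let
$\Gamma'$ be an arbitrary discrete subgroup of $L$, and put
$Y=\Gamma'\bs L$. Finally let $\theta:N\to L$ be a continuous homomorphism
whose values are unipotent matrices.

\begin{definition}\label{alg}
An orbit $zH\subset X\times Y$ of a closed connected subgroup $H$ of
$G\times L$ is called an {\em algebraic correspondence} if the following
conditions hold.

(1) $H$ contains the graph of $\theta$.

(2) The projections $H\to G$ and $zH\to X$ are finite coverings.
\end{definition}

Thus an algebraic correspondence exists only if $\theta$ extends to a finite
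cover of $G$, in such a way that a finite index subgroup of the lift of
$\Gamma$ is sent into a conjugate of $\Gamma'$. Here is our main theorem.

\begin{theorem}\label{main}
Let $\psi$ be a Borel map from $E$ to the space of finite subsets of $Y$
such that $\psi(xn)=\psi(x)\theta(n)$ for any $x\in E$ and $n\in N$. Then
there are finitely many algebraic correspondences whose union contains
$\{x\}\times\psi(x)$ for any $x$ in a residual subset of $E$.
\end{theorem}

In the next statements, $G'$ is another group of the same type as $G$, with
a minimal parabolic subgroup $P'=M'A'N'$ and a discrete subgroup $\Gamma'$.

\begin{corollary}\label{cor}
Let $\theta:N\to N'$ be an isomorphism, and let
$\psi:\Gamma\bs G\to\Gamma'\bs G'$ be a Borel map such that
$\psi(xn)=\psi(x)\theta(n)$. Then $\theta$ extends to an isomorphism
$G\to G'$ which sends a finite index subgroup of $\Gamma$ into a conjugate
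of $\Gamma'$. If the limit set of $\Gamma$ is $G/P$ and $\psi$ is injective,
the extension can be chosen to send $\Gamma$ onto a conjugate of $\Gamma'$.
\end{corollary}

Theorem \ref{main} is deduced from a result on closed invariant sets which
are minimal {\em relative to $E$}. That result also gives the following. For
related results on measures and on $G$-orbits, see \cite{MO2} and \cite{BQ}.

\begin{theorem}\label{dense}
Assume that $G$ is simple, that $\Gamma'$ is a cocompact lattice of $G$, and
that no finite index subgroup of $\Gamma$ is conjugate into $\Gamma'$. If
$xN$ is dense in $E$, then for every $y\in\Gamma'\bs G$ the orbit
$\{(xn,yn)\mid n\in N\}$ is dense in $E\times(\Gamma'\bs G)$.
\end{theorem}

For continuous maps one can forget the parametrization of the orbits.

\begin{theorem}\label{oe}
Let $f:\Gamma\bs G\to\Gamma'\bs G'$ be a continuous map which sends each
$N$-orbit into an $N'$-orbit. Assume that the induced homomorphism
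$\pi_1(\Gamma\bs G)\to\Gamma'$ has Zariski dense image in $G'$. Then there
are a surjective homomorphism $\iota:G\to G'$ and $c\in G'$ such that
$\iota(\Gamma)\subset\Gamma'$ and $f(\Gamma g)\in\Gamma'\iota(g)cN'$ whenever
$\Gamma g\in E$. If $f$ is a topological equivalence, then $\iota$ is an
isomorphism and $\iota(\Gamma)=\Gamma'$.
\end{theorem}

\begin{remark}\label{rem}
Theorem \ref{surf} (2) fails for surfaces of the second kind, and one cannot
give up continuity and the time parameter simultaneously. The measure
theoretic theorems quoted above are not special cases of ours, because a
conull set may be meager.
\end{remark}

Section 2 fixes the notation. Section 3 studies the returns of one
particular dense $N$-orbit. This is the only quantitative recurrence that we
use, and it is the reason why no hypothesis on $\Gamma$ is needed. We prove
Theorem \ref{main} in Section 4 and Theorem \ref{oe} in Section 5. The other
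statements are derived in Section 6, where we also discuss Remark \ref{rem}.

\section{Conventions}

Lie algebras are denoted by the corresponding German letters, and $G$ is
identified with $\Ad(G)$. Let $V$ be the unipotent subgroup opposite to $N$.
The sets $VMAN$ and $NVMA$ are Zariski open in $G$. Since there are no
compact factors, $\fn$ and $\fv$ generate $\fg$, and the centralizer of
$\fn$ in $\fg$ is the center of $\fn$. Polynomials on $N$ and $V$ are taken
in exponential coordinates.

An element $\gamma$ is {\em loxodromic} if $\gamma=gag^{-1}$, where
$a\in M\exp\lambda(\gamma)$ and the Jordan projection $\lambda(\gamma)$ lies
in the open positive chamber of $\fa$. In this case the conjugation
$x\mapsto axa^{-1}$ expands $N$ and contracts $V$. The closed cone generated
by $\lambda(\Gamma)$ is the {\em limit cone} of $\Gamma$.

Let $\Lambda\subset G/P$ be the limit set of $\Gamma$. It is unchanged on
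passing to a finite index subgroup. The set $\{\Gamma g\mid gP\in\Lambda\}$
is the unique $P$-minimal set in $X$. It is a finite disjoint union of
$P^\circ$-minimal sets, which are permuted transitively by $M$
(\cite{LO}, Section 2). The set $E$ is one of them. We put
$$
B=M^\circ A,\qquad B_E=\{b\in MA\mid Eb=E\},\qquad
E_*=\{x\in E\mid \overline{xN}=E\}.
$$
The set $E_*$ is invariant under $B_EN$.

If $G=PSL(2,\R)$, then Zariski dense means nonelementary, $X=T^1\Sigma$, and
the action of $N$ is the horocycle flow. In this case $P$ is connected and
$E$ is the nonwandering set.

We regard $G\times L$ as a closed subgroup of some $GL(m,\R)$, with identity
element $1$. We use the operator norm for matrices. Both projections
$G\times L\to G$ and $X\times Y\to X$ are denoted by $\pi$, and $z$ is said to
lie {\em over} $\pi(z)$. The fiber of $Z\subset X\times Y$ over $x$ is denoted
by $Z_x$. We write
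$$
\hat n=(n,\theta(n)),\qquad \hat N=\{\hat n\mid n\in N\}.
$$
The finite subsets of $Y$ carry the topology of the Hausdorff distance, with
the empty set isolated.

\section{Returns of a horosphere}

We start with two known facts. The first is due to Benoist \cite{B}. The
second is due to Landesberg and Oh (\cite{LO}, Theorem 1.5 and Proposition
1.9), and is classical for surfaces.

\begin{lemma}\label{known}
(1) The limit cone of $\Gamma$ is convex and has nonempty interior.

(2) Let $\gamma=gag^{-1}\in\Gamma$ be loxodromic, written as in Section 2.
If $\lambda(\gamma)$ is in the interior of the limit cone and
$\Gamma g\in E$, then $\Gamma g\in E_*$.
\end{lemma}

Fix $\gamma$ and $g$ as in (2). They exist by (1), and so $E_*$ is a dense
$G_\delta$ subset of $E$. Passing to a power, we assume $a\in B$. Replacing
$\Gamma$ by a conjugate, we assume $g=e$. Thus the point $x_0=\Gamma e$
satisfies
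$$
x_0a=x_0,\qquad E\cap x_0MA=x_0B_E\subset E_*.
$$
For $g\in G$ and $k\in\Z$, we write $g^{(k)}=a^kga^{-k}$. Define
$$
R=\{n\in N\mid x_0n\in x_0VMA\},\qquad T=\{v\in V\mid x_0v\in E\}.
$$

\begin{lemma}\label{return}
The sets $R$ and $T$ are Zariski dense in $N$ and $V$ respectively. For any
$n\in R$, the closure of $\{x_0n^{(k)}\mid k\geq0\}$ is a compact subset of
$E_*$.
\end{lemma}

\bd The set $R$ is the image of $\Gamma\cap NVMA$ under the projection
$NVMA\to N$. Hence it is Zariski dense. Similarly the elements $v\in V$ with
$vP\cap\Gamma\neq\emptyset$ are Zariski dense in $V$. For such $v$ we have
$vP\in\Lambda$, so $x_0v$ belongs to a $P^\circ$-minimal set. This set contains
$x_0=\lim_{k\to\infty} x_0va^{-k}$. Therefore it is $E$, and $v\in T$.

If $x_0n=x_0vb$ with $v\in V$ and $b\in MA$, then
\begin{equation}\label{homoclinic}
x_0n^{(k)}=x_0na^{-k}=x_0v^{(k)}b^{(k)}.
\end{equation}
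As $k\to\infty$, we have $v^{(k)}\to e$, while $b^{(k)}$ stays in $bM$. So the
sequence is bounded, and it accumulates only in $E\cap x_0MA\subset E_*$. \qed

\medskip
On a surface, $x_0$ is tangent to a closed geodesic, and
(\ref{homoclinic}) is obtained by inserting a fixed loop into the geodesic
ray after $k$ turns. This is the device which is applied in \cite{M} to
quasi-minimizing rays. For the periodic ray it gives returns at every scale,
and these are enough to detect the growth of polynomials.

\begin{lemma}\label{poly}
Fix a degree, and consider the polynomial maps $q$ of at most that degree from
$N$ to a finite dimensional normed space. There are a finite set
$R_0\subset R$ and $\kappa>1$ such that the numbers
$$
|q|_k=\max_{n\in R_0}\|q(n^{(k)})\|
$$
are norms and satisfy $|q|_{k+1}\leq\kappa|q|_k$. If $q$ is not constant, then
$|q|_k\to\infty$ as $k\to\infty$.
\end{lemma}

\bd The space of these maps is finite dimensional and $R$ is Zariski dense.
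So $|\cdot|_0$ is a norm for some finite $R_0$. Take for $\kappa$ a bound for
the norm of the operator $q\mapsto q\circ\Ad(a)$. The norm $|q|_k$ is
comparable, uniformly in $k$, to the supremum of $\|q\|$ on the image of the
unit ball under $\Ad(a^k)$. These images exhaust $N$. \qed

\medskip
The next lemma allows us to apply Zariski density to analytic functions.

\begin{lemma}\label{analytic}
Let $\Phi$ be a linear automorphism of $\R^l$ whose eigenvalues have modulus
less than $1$, and let $F$ be real analytic near $0$. Then near $0$, $F$ is the
sum of a series of polynomials $F_r$ with the following property: if
$w\in\R^l$ and $F(\Phi^jw)=0$ for all large $j$, then $F_r(w)=0$ for all $r$.
\end{lemma}

\bd Decompose $\R^l$ according to the moduli of the eigenvalues of $\Phi$.
Give the weight $t>0$ to the coordinates on the summand of modulus $e^{-t}$.
Let $F_r$ be the sum of the monomials of total weight $r$ in the Taylor series
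of $F$. Only finitely many monomials have weight less than a given number.

Assume by induction that $F_{r'}(\Phi^jw)=0$ for all $r'<r$ and $j\geq0$. By
Taylor's formula, $F(\Phi^jw)=F_r(\Phi^jw)+o(e^{-rj})$. Hence
$e^{rj}F_r(\Phi^jw)\to0$. But this sequence has the form
$\sum_\nu p_\nu(j)\omega_\nu^j$, with polynomials $p_\nu$ and $|\omega_\nu|=1$.
Such a sequence tends to $0$ only if it vanishes identically. \qed

\section{Proof of Theorem \ref{main}}

\begin{definition}\label{relmin}
A closed $\hat N$-invariant set $Z\subset E\times Y$ is called {\em minimal
over $E$} if the following conditions hold.

(1) $Z\cap(O\times Y)$ is relatively compact for some nonempty open set
$O\subset E$.

(2) The set $Z_*=Z\cap(E_*\times Y)$ is nonempty, and the $\hat N$-orbit of
any point of $Z_*$ is dense in $Z$.
\end{definition}

The translates $On$, $n\in N$, cover $E_*$. So (1) has two consequences, which
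we use freely. First, any compact subset of $E_*$ has a neighbourhood in $E$
over which $Z$ is relatively compact. Secondly, the orbit closure of any point
of $Z_*$ has points over every point of the open set $ON\supset E_*$.

For $Z$ minimal over $E$, define closed groups
$$
S=\{s\in B\times L\mid s\hat Ns^{-1}=\hat N,\ Zs=Z\},\qquad
S_L=S\cap(\{e\}\times L).
$$

\begin{lemma}\label{closed}
Assume that $Z$ is minimal over $E$ and that $S_L$ is discrete. Then $Z$ is
contained in an algebraic correspondence $z_0H$, and it is invariant under the
identity component of $H\cap\pi^{-1}(P)$.
\end{lemma}

Let us deduce Theorem \ref{main} from this lemma. The cardinality of $\psi(x)$
is an invariant Borel function, and $N$ has a dense orbit in $E$. So the
cardinality equals a constant $r$ on a residual set. We use induction on $r$,
the case $r=0$ being trivial.

Since $\psi$ is Borel, there is a dense $G_\delta$ set $E_0\subset E_*$ such
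that $\psi|_{E_0}$ is continuous and has cardinality $r$. Let $Z'$ be the
closure of $\bigcup_{x\in E_0}\{x\}\times\psi(x)$. By continuity,
$Z'_x=\{x\}\times\psi(x)$ for $x\in E_0$, and $Z'$ satisfies condition (1) of
Definition \ref{relmin}. For any $n\in N$, the points of $Z'$ over
$E_0\cap E_0n^{-1}$ are dense in $Z'$, and $\hat n$ sends them into $Z'$. Thus
$Z'$ is $\hat N$-invariant.

Fix $x_1\in E_0$. Choose $z\in Z'_{x_1}$ whose orbit closure $Z$ has the least
number of points over $x_1$. The orbit closure of any point of $Z_*$ meets
$Z_{x_1}$. By the choice of $z$ it contains all of $Z_{x_1}$, and hence it is
$Z$. So $Z$ is minimal over $E$. The group $S_L$ preserves the finite set
$Z_{x_1}$, and the stabilizers of points are discrete. Hence $S_L$ is discrete,
and Lemma \ref{closed} gives an algebraic correspondence $z_0H\supset Z$. Now
remove from $\psi(x)$ the points $y$ with $(x,y)\in z_0H$. The new map is Borel
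and equivariant, and its cardinality on $E_0$ is less than $r$. This completes
the induction.

\bigskip
In the rest of this section, $Z$ is as in Lemma \ref{closed}. We shall build
$H$ in two steps, first over $B$ and then over $V$. Notice that
\begin{equation}\label{spread}
\mbox{if $s\in B\times L$ normalizes $\hat N$, $z\in Z_*$ and $zs\in Z$,
then $s\in S$.}
\end{equation}
Indeed $zs\in Z_*$, and so
$Zs=\overline{z\hat N}s=\overline{zs\hat N}=Z$.

The first step is a form of the polynomial divergence argument of Ratner
\cite{R1} and Margulis \cite{Mg}. Its use with returns at every scale follows
\cite{MMO}, \cite{BO} and \cite{LeO}.

\begin{lemma}\label{drift}
Let $C\subset B_E$ be compact. There is a neighbourhood of $1$ in $B\times L$
with the following property. If $s$ is in this neighbourhood, $z\in Z$ lies
over $x_0C$, and $zs\in Z$, then $s\in S$.
\end{lemma}

\bd Suppose not. Then there are $z_i\in Z$ over $x_0b_i$, $b_i\in C$, and
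$s_i=(\beta_i,l_i)\to1$ such that $z_is_i\in Z$ and $s_i\notin S$. Put
$$
D_i(n)=\theta(n)^{-1}l_i\,\theta(\beta_i^{-1}n\beta_i).
$$
This is a matrix valued polynomial of degree at most $2d$. It is not constant,
since $s_i$ does not normalize $\hat N$ by (\ref{spread}). Moving $z_is_i$ by
the element of $\hat N$ over $\beta_i^{-1}n\beta_i$, we get
\begin{equation}\label{pair}
z_i\hat n\in Z,\qquad z_i\hat n\,(\beta_i,D_i(n))\in Z\qquad(n\in N).
\end{equation}

Apply Lemma \ref{poly} to $q_i(n)=D_i(b_i^{-1}nb_i)-1$. Choose $\eta>0$ so
small that $\kappa\eta<1$ and $S_L$ has no element $(e,c)$ with
$0<\|c-1\|\leq\kappa\eta$. Let $k_i$ be the least $k\geq0$ with
$|q_i|_k\geq\eta$. Since $q_i\to0$, we have $k_i\to\infty$, and
$|q_i|_{k_i}\leq\kappa\eta$ for large $i$. Along a subsequence, the polynomials
$n\mapsto q_i(n^{(k_i)})$ converge to a polynomial $q$, and there is $n\in R_0$
with $\eta\leq\|q(n)\|\leq\kappa\eta$. Put
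$$
n_i=b_i^{-1}n^{(k_i)}b_i,\qquad c=1+q(n)=\lim D_i(n_i)\in L.
$$
The point $z_i\hat n_i$ lies over $x_0n^{(k_i)}b_i$, which stays in a compact
subset of $E_*$ by Lemma \ref{return}. So we may assume
$z_i\hat n_i\to z\in Z_*$. By (\ref{pair}), $z(e,c)\in Z$.

We claim that $c$ centralizes $\theta(N)$. Fix $u\in N$. We have
$n_iu=b_i^{-1}(nu_i)^{(k_i)}b_i$, where $u_i=(b_iub_i^{-1})^{(-k_i)}\to e$.
Hence $D_i(n_iu)\to c$. On the other hand,
$$
D_i(n_iu)=\theta(u)^{-1}D_i(n_i)\theta(\beta_i^{-1}u\beta_i)
\to\theta(u)^{-1}c\,\theta(u).
$$
This shows the claim. Now $(e,c)\in S_L$ by (\ref{spread}), against the choice
of $\eta$. \qed

\medskip
The lemma shows that the fibers of $Z$ over $x_0B_E$ are discrete. Since they
are compact, they are finite.

It also shows that $\pi(S)$ contains a neighbourhood of $e$ in $B$. In fact,
let $\beta_i\to e$ in $B$, and choose points of $Z$ over $x_0\beta_i$. A
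subsequence converges to some $z\in Z_{x_0}$. Its terms have the form
$z(\beta_i,l_i)$ with $l_i\to1$, and so $(\beta_i,l_i)\in S$ for large $i$.
Since $S_L$ is discrete, it follows that {\em $\pi:S^\circ\to B$ is a
covering}.

Choose $\hat a\in S^\circ$ over $a$. It permutes the finite set $Z_{x_0}$.
Replacing $a$ and $\hat a$ by a power, we assume that it fixes every point of
$Z_{x_0}$. For $w\in GL(m,\R)$, write $w^{(k)}=\hat a^kw\hat a^{-k}$. This is
compatible with the earlier notation under $\pi$ and under $n\mapsto\hat n$.
Put
$$
U^\mp=\{w\in GL(m,\R)\mid w^{(k)}\to1\ \mbox{ as }\ k\to\pm\infty\}.
$$
Decompose $\R^m$ according to the moduli of the eigenvalues of $\hat a$. Then
$U^-$ and $U^+$ are the two block unitriangular groups, and $\hat N\subset U^+$.

The group $S^\circ$ is block diagonal. Indeed it is locally isomorphic to $MA$,
so $\hat a$ is the product of a central element of $S^\circ$ and an element of a
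compact subgroup. The central element defines the same decomposition of $\R^m$
as $\hat a$ does.

By the block triangular decomposition of matrices, $Q=U^-S^\circ$ is a closed
subgroup, and
$$
\MM=U^-S^\circ\hat N
$$
is an embedded analytic submanifold of $GL(m,\R)$, diffeomorphic to the product
of the three factors. It is invariant under $Q$ on the left and under
$S^\circ\hat N$ on the right.

\begin{lemma}\label{local}
Let $z\in Z$ lie over $x_0B_E$. If $w\in G\times L$ is sufficiently near $1$
and $zw\in Z$, then $w=us\hat n$, where $u\in U^-\cap(V\times L)$,
$s\in S^\circ$ and $\hat n\in\hat N$ are near $1$.
\end{lemma}

\bd Write $\pi(w)=v\beta n\in VBN$, and lift $\beta$ to $s\in S^\circ$ near $1$.
Then $u=w\hat n^{-1}s^{-1}=(v,l)$ satisfies $zu\in Z$. We have to show that
$u^{(k)}=(v^{(k)},l_k)$ tends to $1$.

The points $z_k=z\hat a^{-k}$ lie over $x_0C$ for a compact set $C\subset B_E$,
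and $z_ku^{(k)}\in Z$. By Lemma \ref{drift} there is $\epsilon\in(0,1)$ such
that, for $z'\in Z$ over $x_0C$, the conditions $z'(e,l')\in Z$ and
$\|l'-1\|\leq\epsilon$ imply $l'=1$. By compactness we get the following,
uniformly in $z'$:
\begin{equation}\label{gap}
\mbox{if $z'(v',l')\in Z$, $\|l'-1\|\leq\epsilon$ and $v'\to e$, then
$l'\to1$.}
\end{equation}
Choose $\epsilon'>0$ such that $\|l_k-1\|\leq\epsilon'$ implies
$\|l_{k+1}-1\|\leq\epsilon$. If $w$ is near enough to $1$, then all the
$v^{(k)}$, $k\geq0$, are so small that by (\ref{gap}),
$\|l_k-1\|\leq\epsilon$ implies $\|l_k-1\|\leq\epsilon'$. By induction,
$\|l_k-1\|\leq\epsilon$ for all $k\geq0$. Since $v^{(k)}\to e$, (\ref{gap})
gives $l_k\to1$. \qed

\medskip
For $z\in Z_{x_0}$, put
$$
\Xi(z)=\{u\in U^-\cap(V\times L)\mid zu\in Z\}.
$$
This set is invariant under conjugation by $\hat a$. Given $v\in T$, choose
points of $Z$ over $x_0v^{(k)}$ for large $k$. They accumulate at some
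$z\in Z_{x_0}$. By Lemma \ref{local}, $v^{(k)}\in\pi(\Xi(z))$ for some $k$, and
hence $v\in\pi(\Xi(z))$. Thus finitely many sets $\pi(\Xi(z))$ cover $T$. We fix
$z_0\in Z_{x_0}$ such that $\Xi=\Xi(z_0)$ has Zariski dense image in $V$.

In general $\Xi$ is a fractal set, and $Z$ has no invariance in the direction of
$V$. The next lemma is a substitute for such invariance.

\begin{lemma}\label{key}
There is a neighbourhood of $(e,1)$ in $N\times\Xi$ on which
$\hat n^{-1}u\in\MM$.
\end{lemma}

\bd First let $n\in R$, and write $x_0n=x_0vb$. By (\ref{homoclinic}), the point
$z_0\hat n\hat a^{-k}$ of $Z$ lies over $x_0v^{(k)}b^{(k)}$. Along a subsequence,
$b^{(k)}\to b_\infty\in B_E$, and these points converge to some $z\in Z$ over
$x_0b_\infty$. Thus for large $k$ in the subsequence,
\begin{equation}\label{land}
z_0\hat n\hat a^{-k}=zw_k,\qquad w_k\to1,\qquad
\pi(w_k)=b_\infty^{-1}v^{(k)}b^{(k)}\in VMA.
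\end{equation}
Fix $k$ such that $w_k$ lies in an open neighbourhood of $1$ where Lemma
\ref{local} holds for $z$. Then $w_k\in Q$. For any $u\in\Xi$ and $j\geq0$, the
point
$$
z_0u^{(j)}\hat n\hat a^{-k}=zw_k\,(\hat n^{-1}u^{(j)}\hat n)^{(k)}
$$
belongs to $Z$. For large $j$, Lemma \ref{local} gives
$w_k(\hat n^{-1}u^{(j)}\hat n)^{(k)}\in\MM$. By the invariance of $\MM$, this
means $\hat n^{-1}u^{(j)}\in\MM$. Replacing $j$ by $2j$ and conjugating by
$\hat a^{-j}$, we obtain
\begin{equation}\label{eventual}
(\hat n^{(-j)})^{-1}u^{(j)}\in\MM\quad\mbox{for all large $j$.}
\end{equation}

Here the meaning of ``large'' depends on $n\in R$ and $u\in\Xi$. To remove this
dependence, let $f$ be a vector valued analytic function near $1\in GL(m,\R)$
whose zero set is locally $\MM$. Consider $F(n,u)=f(\hat n^{-1}u)$, in
exponential coordinates, as a function near $0$ in $\fn\oplus\fu^-$. Apply Lemma
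\ref{analytic} with $\Phi=\Ad(a^{-1})\oplus\Ad(\hat a)$. By (\ref{eventual}),
each polynomial $F_r$ vanishes on $R\times\Xi$. Since $R$ is Zariski dense, it
vanishes on $N\times\Xi$. Hence so does $F=\sum F_r$, near $(e,1)$. \qed

\begin{lemma}\label{group}
There is a closed connected subgroup $H$ of $G\times L$ containing
$S^\circ\hat N$ such that $\pi:H\to G$ is a finite covering and the following
holds. For any $z\in Z_*$, if $w\in G\times L$ is sufficiently near $1$ and
$zw\in Z$, then $w\in H$.
\end{lemma}

\bd Choose a small connected open neighbourhood $W$ of $e$ in $N$ and a small
open neighbourhood $W'$ of $1$ in $G\times L$. Put
$$
\HH=\{g\in W'\mid f(\hat n^{-1}g)=0\ \mbox{ for all }n\in W\}.
$$
This set is closed in $W'$. By analyticity, $g\in W'$ belongs to $\HH$ as soon as
the equation holds on a nonempty open subset of $W$.

Let $\OO=Q\bs\MM$. It is the $\hat N$-orbit of the base point in
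$Q\bs GL(m,\R)$, and an embedded submanifold. The condition $g\in\HH$ says that
$g$ maps a certain neighbourhood of the base point in $\OO$ into $\OO$. If $g$
is near $1$, this map is $C^1$ near the identity, and so its image contains a
fixed neighbourhood of the base point. It follows that $g'g^{-1}\in\HH$ for any
$g,g'\in\HH$ near $1$. By the local form of Cartan's closed subgroup theorem
(\cite{Bo}, III, \S8.2, Theorem 2), there is a Lie subalgebra $\fh$ of
$\fg\oplus{\mathfrak l}$ such that $\HH$ coincides near $1$ with the
exponential of a neighbourhood of $0$ in $\fh$.

Near $1$, the set $\HH$ contains $S^\circ$ and $\hat N$, and by Lemma \ref{key}
it contains $\Xi$. It is contained in $\MM$. Therefore
$$
\fh=(\fh\cap\fu^-)\oplus\fs\oplus\hat\fn.
$$
Let $H$ be the connected Lie subgroup with Lie algebra $\fh$. It contains
$S^\circ$, and in particular $\hat a$. Conjugating by $\hat a$, we see that
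$\log\Xi\subset\fh$. The projection $\pi$ maps $\fs\oplus\hat\fn$ isomorphically
onto the Lie algebra of $P$. It maps $\fh\cap\fu^-$ into $\fv$, and in fact onto
$\fv$, because $\pi(\Xi)$ is Zariski dense. Thus $\pi:\fh\to\fg$ is surjective,
and its kernel $\fj$ lies in $\fu^-$.

The linear form $\xi\mapsto{\rm tr}(\ad\,\xi|_\fj)$ on $\fh$ vanishes on
$[\fh,\fh]$. It also vanishes on $\fj$, which consists of nilpotent matrices.
Since $\fh/\fj$ is semisimple, the form is zero. Hence
$\det(\Ad(\hat a)|_\fj)=1$. But $\Ad(\hat a)$ contracts $\fu^-$. We conclude that
$\fj=0$. So $H$ is a connected semisimple matrix group. Such a group is closed
and has finite center, and therefore $H\to G$ is a finite covering.

The last assertion holds for $z=z_0$ by Lemma \ref{local}, since the factor $u$
there belongs to $\Xi$. Let $W''$ be an open neighbourhood of $1$ on which it
holds. For any $z\in Z_*$, there are $n\in N$ and $h\in W''$ with
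$z\hat n=z_0h$. Then $h\in H$. If $zw\in Z$ and $w$ is near $1$, then
$h\hat n^{-1}w\hat n\in W''$ also moves $z_0$ into $Z$. Hence it belongs to $H$,
and so does $w$. \qed

\bigskip
{\sc Proof of Lemma \ref{closed}.} Let $\tilde\Gamma$ and $\tilde B$ be the
preimages of $\Gamma$ and $MA$ in $H$. We show that $z_0\tilde\Gamma$ is finite.
The group $S^\circ$ has finite index in $\tilde B$, and the fibers of $Z$ over
$x_0MA$ are finite. So the set $I$ of the points of $Z\tilde B$ over $x_0$ is
finite.

Let $\delta\in\Gamma\cap NVMA$, and write $\delta=n(vb)^{-1}$. Then
$x_0n=x_0vb$, and we have (\ref{land}). By Lemma \ref{group}, $w_k\in H$ for
large $k$. Thus $z=z_0h$, where
$$
h=\hat n\hat a^{-k}w_k^{-1}\in H,\qquad \pi(h)=\delta a^{-k}b_\infty.
$$
Hence $z_0\tilde\delta\in I$ for any lift $\tilde\delta\in H$ of $\delta$. Since
$\Gamma$ is Zariski dense and the Zariski topology is Noetherian, finitely many
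right translates of $NVMA$ by elements of $\Gamma$ cover $G$. So
$z_0\tilde\Gamma$ is contained in finitely many translates of $I$.

Now $z_0\tilde\Gamma$ is the fiber of $z_0H$ over $x_0$. Therefore $z_0H\to X$ is
a finite covering. In particular $z_0H$ is closed, and it contains
$Z=\overline{z_0\hat N}$. Finally $Z$ is invariant under $S^\circ\hat N$, which
is the identity component of $H\cap\pi^{-1}(P)$. \qed

\medskip
This finishes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{oe}}

As in \cite{Mar}, the point is to recover the action of $A$ from the orbits of
$N$. The last step, by means of the limit cone, is the usual route to marked
length rigidity; compare \cite{DK}.

Lift $f$ to a map from the universal cover of $G$ to $G'$, equivariant under
the induced homomorphism. The image of the central subgroup $\pi_1(G)$
centralizes a Zariski dense subgroup of $G'$, so it is trivial. Thus we get a
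homomorphism $\rho:\Gamma\to\Gamma'$ and a $\rho$-equivariant map $G\to G'$. The
image of a coset $gN$ in $G'/N'$ is connected and countable, and hence is a
point. So we obtain a continuous $\rho$-equivariant map
$$
\varphi:G/N\to G'/N'.
$$
The groups $MA$ and $M'A'$ act properly on these spaces from the right. Put
$\tilde E=\{gN\mid\Gamma g\in E\}$.

Let $H$ be the identity component of the real points of the Zariski closure of
the graph of $\rho$. It projects onto $G$ and onto $G'$. Therefore it is
semisimple with trivial center and no compact factors, and $H\cong G\times G_1$,
where $G_1$ is the kernel of $H\to G$. Let $\Gamma_0$ be the finite index normal
subgroup of $\Gamma$ over which the graph lies in $H$. The graph of
$\rho|_{\Gamma_0}$ is discrete and Zariski dense in $H$.

Call $\gamma\in\Gamma_0$ {\em interior} if the Jordan projection of
$(\gamma,\rho(\gamma))$ lies in the interior of the limit cone of this graph.
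Then $\gamma$ and $\rho(\gamma)$ are loxodromic, and $\lambda(\gamma)$ is in the
interior of the limit cone of $\Gamma$. As in Section 2, write $\gamma=gag^{-1}$
and $\rho(\gamma)=g'a'g'^{-1}$, choosing $g$ so that $\Gamma g\in E$.

\begin{lemma}\label{ray}
If $\gamma$ is interior, then $\varphi(gN)\in g'P'/N'$.
\end{lemma}

\bd Let $w_0$ span the line $\bigwedge^{\dim\fn'}\fn'$ in
$\bigwedge^{\dim\fn'}\fg'$. It generates an irreducible $G'$-module. The line
$\R w_0$ is the highest weight space, its stabilizer is $P'$, and $N'$ fixes
$w_0$. So $w=\varphi(gN)w_0$ is a well defined vector. The element
$\rho(\gamma)$ has a simple eigenvalue of greatest modulus $\chi$, with
eigenvector $g'w_0$. Let $\ell$ be the corresponding linear eigenform.

Assume that $w\notin\R g'w_0$. Then $\chi^k\|\rho(\gamma)^{-k}w\|\to\infty$.
Along a subsequence, the vectors $\rho(\gamma)^{-k}w$, normalized to length one,
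converge to some $w_\infty$. By irreducibility and Zariski density in $H$, there
is $\delta\in\Gamma_0$ such that
$$
\ell(\rho(\delta)w_\infty)\neq0,\qquad g^{-1}\delta g=vbn\in VMAN.
$$
By the first condition, $\rho(\gamma^k\delta\gamma^{-k})w$ is unbounded for
$k\geq0$. By the second, the points
$$
\gamma^k\delta\gamma^{-k}gN=g\,(a^kva^{-k})(a^kba^{-k})N\qquad(k\geq0)
$$
stay in a compact set. This contradicts the continuity of $\varphi$. \qed

\medskip
Thus we can choose $g'$ so that $\varphi(gN)=g'N'$. By equivariance,
$\varphi(gaN)=g'a'N'$. The $\Gamma$-orbit of $gN$ is dense in $\tilde E$ by Lemma
\ref{known}. Hence $(a,a')$ belongs to the closed group
$$
D=\{(b,b')\in B_E\times M'A'\mid
\varphi(qb)=\varphi(q)b'\ \mbox{ for all }q\in\tilde E\}.
$$
Evaluating at one point $q$, we see that $b'$ stays bounded on $D$ when $b$ does.
So the image of $D$ in $\fa\oplus\fa'$ is a closed subgroup whose projection to
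$\fa$ is proper. A closed subgroup is cocompact in its linear span. Therefore the
span projects injectively to $\fa$. On the other hand, the span contains the
Jordan projections of $(\gamma,\rho(\gamma))$ for all interior $\gamma$. By Lemma
\ref{known} (1), its dimension is at least the real rank of $H$. So $G_1$ has
real rank zero, and it is trivial.

Consequently $H$ is the graph of a surjective homomorphism $\iota:G\to G'$, and
$\rho=\iota$ on $\Gamma_0$. For any $\delta\in\Gamma$, the element
$\iota(\delta)^{-1}\rho(\delta)$ centralizes $\iota(\Gamma_0)$, which is Zariski
dense. Hence $\rho=\iota$ on $\Gamma$.

Fix an interior $\gamma$, and put $c=\iota(g)^{-1}g'$. The groups
$\iota(gNg^{-1})$ and $g'N'g'^{-1}$ are both equal to the subgroup expanded by
$\rho(\gamma)$. So $hN\mapsto\iota(h)cN'$ is a well defined equivariant map. It
agrees with $\varphi$ at $gN$, and therefore on $\tilde E$.

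If $f$ is a topological equivalence, then $\rho(\Gamma)=\Gamma'$. Applying the
result to $f^{-1}$, we get $\dim G=\dim G'$. Since $G$ has trivial center,
$\iota$ is an isomorphism. \qed

\section{Examples and remarks}

{\sc Proof of Corollary \ref{cor}}. Take $L=G'$. The proof of Theorem \ref{main}
gives a set $Z$, minimal over $E$, which is the graph of $\psi$ over a residual
subset of $E$. Moreover $Z\subset z_0H$ as in Lemma \ref{closed}.

The algebra $\fh$ is the graph of a homomorphism $\fg\to\fg'$ extending
$d\theta$. It is injective, because every simple ideal of $\fg$ meets $\fn$. Its
image is semisimple, and so is stable under some Cartan involution of $\fg'$.
Thus the image contains $\fn'$ and an opposite of $\fn'$, and it equals $\fg'$.
Hence $H$ is the graph of an isomorphism $\iota:G\to G'$. Take $g'\in G'$ with
$(\Gamma,\Gamma'g')\in z_0H$. Then $z_0H\cong\Delta\bs G$, where
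$$
\Delta=\{\gamma\in\Gamma\mid\iota(\gamma)\in g'^{-1}\Gamma'g'\}
$$
has finite index in $\Gamma$. This is the first assertion.

Now assume either that $\Lambda=G/P$ or that $P$ is connected. Then the set
$\{\Delta g\mid gP\in\Lambda\}$ is $P^\circ$-minimal; in the former case this
follows from the connectedness of $\Delta\bs G$. So it coincides with the closed
$P^\circ$-invariant subset $Z$. Since some fiber of $Z$ is a single point, we get
$\Delta=\Gamma$, and
\begin{equation}\label{affine}
\psi(\Gamma g)=\Gamma'g'\iota(g)\quad\mbox{on a residual subset of $E$.}
\end{equation}
The right hand side is a covering map of $\Gamma'\bs G'$. If $\Lambda=G/P$, then
$E=X$, and the covering sends the exceptional meager set to a meager set. So
(\ref{affine}) holds on some entire fiber of the covering. If $\psi$ is
injective, the degree is one, that is, $\iota(\Gamma)=g'^{-1}\Gamma'g'$. \qed

\begin{lemma}\label{aut}
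An automorphism $\iota$ of $G$ which fixes $N$ pointwise is the conjugation by an
element of the center of $N$.
\end{lemma}

\bd Let $\xi\in\fa$ be in the open positive chamber. The vector $\iota\xi-\xi$
centralizes $\fn$. So it lies in the center of $\fn$, where $\ad\,\xi$ is
invertible. After composing with the conjugation by a central element of $N$, we
may assume $\iota\xi=\xi$. Then $\iota$ preserves $\fv$. It fixes $\fv$ pointwise,
since $\fv$ is dual to $\fn$ under the Killing form. As $\fn$ and $\fv$ generate
$\fg$, it is the identity. \qed

\medskip
{\sc Proof of Theorem \ref{surf}}. Here $G=G'=PSL(2,\R)$, $P$ is connected, and
$\theta$ is the identity. By (\ref{affine}) and Lemma \ref{aut}, we have
$\psi(\Gamma g)=\Gamma'g''gc$ on a residual subset of $E$, where $c\in N$ and
$g''\Gamma g''^{-1}\subset\Gamma'$. This is (1). Statement (2) was shown after
(\ref{affine}). Statement (3) follows from Theorem \ref{oe}, since every
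automorphism of $PSL(2,\R)$ is induced by an isometry of the hyperbolic plane.
\qed

\medskip
{\sc Proof of Theorem \ref{dense}}. Take $L=G$, and let $\theta$ be the
inclusion. Since $Y$ is compact, any closed invariant subset of $E\times Y$ which
meets $E_*\times Y$ projects onto $E$. By Zorn's lemma, the orbit closure of
$(x,y)$ contains a set $Z$ minimal over $E$. We shall show that $Z=E\times Y$.

If $S_L$ were discrete, Lemmata \ref{closed} and \ref{aut} would conjugate a
finite index subgroup of $\Gamma$ into $\Gamma'$. So $Z$ is invariant under
$\{e\}\times U$, where $U$ is a one parameter subgroup of the center of $N$. For
$PSL(2,\R)$ this ends the proof, since $U$ acts minimally on $Y$.

In general we use the following results of Ratner \cite{R3} and of Dani and
Margulis (\cite{DM}, Theorems 2.1 and 3.4). There is a countable family $\FF$ of
closed connected subgroups $F$, each meeting $\Gamma'$ in a lattice, such that for
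any $g\in G$ the closure of $\Gamma'gU$ is $\Gamma'Fg$, where $F$ is the smallest
member of $\FF$ containing $gUg^{-1}$. Moreover the $\Gamma'$-orbit of a vector
$p_F$ spanning $\bigwedge^{\dim F}{\mathfrak f}$ is closed and discrete in
$\bigwedge^{\dim F}\fg$. Normalize $\pm p_F$ so that the corresponding Haar
measure gives covolume one to $F\cap\Gamma'$. For a point $z=(x',\Gamma'g)$ of
$Z$, with $F$ as above, put $w(z)=\pm\Ad(g^{-1})p_F$. This is well defined. Since
$N$ centralizes $U$, we have $w(z\hat n)=\Ad(n^{-1})w(z)$.

The set $Z$ is a countable union of closed sets $Z\cap(E\times\Gamma'C)$, where
$C$ is a compact subset of $\{g\mid gUg^{-1}\subset F\}$ for some $F\in\FF$. By
Baire's theorem, one of them has nonempty interior $W$ in $Z$. Choose it with
$\dim F$ least. The points of $W\hat N$ whose $U$-orbit closure has dimension
$\dim F$ then form a dense invariant subset $Z_1$ of $Z$. On $Z_1\cap W$ we have
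$w\in\pm\Ad(C^{-1})p_F$.

Take $R_0$ as in Lemma \ref{poly}, for the degree of the representation of $N$ on
$\bigwedge^{\dim F}\fg$. The points $x_0$ and $x_0n^{(k)}$, for $n\in R_0$ and
$k\geq0$, lie in a compact subset of $E_*$. The part of $Z$ over this set is
covered by finitely many translates $W\hat n$. So $w$ is bounded on $Z_1$ near
that part. Let $z_i\in Z_1$ converge to a point over $x_0$. We may assume
$w(z_i)\to w_\infty=\pm\Ad(g^{-1})p_F$ for some $g\in G$. The vectors
$\Ad(n^{(k)})^{-1}w_\infty$, for $n\in R_0$ and $k\geq0$, are then bounded. By
Lemma \ref{poly}, $N$ fixes $w_\infty$.

Thus the stabilizer $G_F$ of $p_F$ contains $gNg^{-1}$. The set $\Gamma'G_F$ is
closed, and $N$ acts minimally on $Y$ \cite{V}. Hence $\Gamma'G_F=G$, and so
$G_F=G$. This means that $F$ is normal, and therefore $F=G$. Consequently $Z$
contains $\{x'\}\times Y$ for every $x'$ in the dense set $\pi(Z_1)$. \qed

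\medskip
Tight surfaces are of the first kind \cite{M}, and there is a continuum of
isometry classes of them. By Theorem \ref{surf}, they give a continuum of flows
without minimal sets, no two of which are topologically equivalent or Borel
isomorphic.

Let us turn to Remark \ref{rem}. Miller and Rosendal \cite{MR} showed that any
two free Borel flows without Borel transversals are related by a Borel bijection
which sends each orbit homeomorphically onto an orbit. This applies to the
horocycle flows of any two closed surfaces. So Theorem \ref{surf} (3) has no
Borel version. Notice also that the word ``residual'' cannot be removed from
Theorem \ref{surf} (1), since one can shift $\psi$ along a single orbit. The
next example concerns Theorem \ref{surf} (2).

\begin{example}
Consider the infinite cyclic cover of a closed hyperbolic surface of genus $3$
which is dual to a nonseparating simple closed geodesic. Let $C_0$ be one of the
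halves bounded by a lift of the geodesic. Let $C_1$ be the union of $C_0$ and an
adjacent embedded pair of pants with geodesic boundary. Then $C_0\subset C_1$, and
$C_1$ is contained in a deck translate of $C_0$. Let $\Sigma_i$ be the complete
surface with convex core $C_i$. These two surfaces have different numbers of
funnels.

Let $X_i\subset T^1\Sigma_i$ consist of the vectors whose positive endpoint is not
in the closure of a complementary interval of the limit set. The geodesic ray of
such a vector eventually stays in the interior of $C_i$. So the two inclusions
above induce injective Borel semiconjugacies $X_0\to X_1$ and $X_1\to X_0$. By the
Schr\"oder--Bernstein argument, the flows on $X_0$ and $X_1$ are Borel isomorphic.
On the complement of $X_i$, the flow is free and has an uncountable Borel
transversal, so it is Borel isomorphic to the translation flow on $\R\times\R$.
Hence the horocycle flows of $\Sigma_0$ and $\Sigma_1$ are Borel isomorphic,
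although the surfaces are not isometric.
\end{example}

In Lemma \ref{closed} the group $S_L$ is assumed to be discrete, and Theorem
\ref{dense} treats the opposite case only for special targets. We do not know the
answer in general.

\begin{question}
Is every set which is minimal over $E$ an open and closed subset of
$zH\cap(E\times Y)$, for some closed orbit $zH$ of a subgroup of $G\times L$?
\end{question}

\end{document}
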